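\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\bb}{\mathbf b}
\newcommand{\ecal}{\mathcal E}
\newcommand{\fcal}{\mathcal F}
\newcommand{\gcal}{\mathcal G}
\newcommand{\hcal}{\mathcal H}
\newcommand{\ncal}{\mathcal N}
\newcommand{\ocal}{\mathcal O}
\newcommand{\pcal}{\mathcal P}
\newcommand{\scal}{\mathcal S}
\renewcommand{\phi}{\varphi}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{mainprop}{{\sc Proposition}}
\newtheorem{maindefin}{{\sc Definition}}
\newtheorem{lem}{{\sc Lemma}}[section]
\newtheorem{cor}[lem]{{\sc Corollary}}
\newtheorem{prop}[lem]{{\sc Proposition}}

\title[Real nodal sets on congruence surfaces]{Real nodal sets and their intersections with geodesics on congruence surfaces}
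\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_q$ be the principal congruence cover of level $q$ of a compact arithmetic hyperbolic surface defined over $\Q$. We fix $q$ and let the eigenvalue tend to infinity. For almost every orthonormal basis of eigenfunctions we prove the nodal predictions of the random wave model, up to an error and an exceptional density which are arbitrarily small when $q$ is large. The real nodal sets are equidistributed, the number of nodal domains obeys the Nazarov--Sodin law, and a proportion $1/\sqrt2$ of the complex intersection points with any given geodesic are real. In particular, there are closed hyperbolic surfaces on which Courant's bound has the correct order of magnitude.
\end{abstract}

\maketitle

Let $M$ be a closed surface with chaotic geodesic flow, and let $\{\phi_j\}$ be a real orthonormal basis of eigenfunctions, $\Delta\phi_j=\lambda_j^2\phi_j$. We write $\ncal_{\phi_j}$ for the nodal set and $N(\phi_j)$ for the number of nodal domains. Berry's model \cite{Be} compares $\phi_j$, at the scale $1/\lambda_j$, with the centered Gaussian field $\fcal$ on $\R^2$ with covariance $J_0(|x-y|)$. For $f\in C(M)$ and a geodesic arc $\gamma$, it predicts that
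\begin{equation}\label{PRED}
\frac1{\lambda_j}\int_{\ncal_{\phi_j}} f\,d\hcal^1\to\frac1{2\sqrt2}\int_M f\,dV,\quad
\frac{\#(\ncal_{\phi_j}\cap\gamma)}{\lambda_j}\to\frac{|\gamma|}{\pi\sqrt2},\quad
\frac{N(\phi_j)}{\lambda_j^2}\to c_{NS}\operatorname{Area}(M).
\end{equation}
Here $c_{NS}>0$ is the Nazarov--Sodin constant (see \cite{BS,NS2} and \S\ref{APP}).

Zelditch \cite{Z} obtained a complex analogue of the second prediction. On an analytic surface with ergodic flow, and along a subsequence of density one, the complex zeros of $\phi_j$ on an asymmetric periodic geodesic approach the real geodesic with density $\lambda_j/\pi$. He asked what proportion of these zeros are real, and he regarded the equidistribution of real nodal sets as out of reach. In this article we prove all three predictions, up to any prescribed error, on suitable fixed hyperbolic surfaces.

We first describe the surfaces. Let $B\subset M_2(\R)$ be an indefinite quaternion division algebra over $\Q$ and let $\ocal\subset B$ be an order. Put
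$$\Gamma(q)=\{\alpha\in1+q\ocal:\det\alpha=1\},\qquad M_q=\Gamma(q)\backslash\HH,\qquad V_q=\operatorname{Area}(M_q).$$
The group $\Gamma(1)$ is cocompact in $G=SL_2(\R)$ and normalizes $\Gamma(q)$. For $q\ge3$, $M_q$ is a closed hyperbolic surface. Its unit speed geodesics are the curves $\gamma_g(t)=ga_t\cdot i$, where $g\in G$ and $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. The restriction of an eigenfunction to a geodesic continues holomorphically to the strip
$$S=\{t+i\tau:|\tau|<\pi/2\}$$
(see \S\ref{TUBE}). We denote the continuation by $\phi^{\C}(\gamma(t+i\tau))$ and count its zeros with multiplicity. Implied constants may depend on $\ocal$, but not on $q$ unless this is indicated.

The spectrum of $M_q$ is not simple, so a basis has to be chosen. We choose it as is customary on the sphere \cite{Z3}.

\begin{maindefin}
A random eigenbasis of $M_q$ is obtained by choosing a Haar distributed orthonormal basis in each real eigenspace of $\Delta$, independently for different eigenspaces. The phrase ``almost every eigenbasis'' refers to this measure.
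\end{maindefin}

The members of such a basis are exact eigenfunctions. Different eigenvalues are never superposed, and the multiplicities on a fixed $M_q$ are not expected to grow with $\lambda$.

\subsection{A key Proposition}
For an eigenspace $E$ with eigenvalue $\lambda_E^2=\frac14+r_E^2$, let $\Pi_E(z,z')$ be the kernel of the orthogonal projection onto $E$. Let $\Phi_r(d)=P_{-1/2+ir}(\cosh d)$ be the spherical function. The usual local Weyl law describes sums of $\Pi_E$ over many eigenvalues. The following version has the absolute value inside the sum.

\begin{mainprop}[Local Weyl law for single eigenspaces]\label{LWL}
There is an absolute constant $T_0$ with the following property. Let $A>0$, $q\ge3$, $T\ge T_0$ and $g\in G$, and let $z_1,z_2\in\HH$ lie within distance $A/T$ of $i$. Then
$$\sum_{T/2<\lambda_E\le T}\int_0^1\Big|\Pi_E(ga_tz_1,ga_tz_2)-\frac{\dim E}{V_q}\,\Phi_{r_E}\big(d(z_1,z_2)\big)\Big|\,dt\ \ll_A\ \frac{T^2}{\sqrt q}.$$
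\end{mainprop}

By Weyl's law, the numbers $\dim E/V_q$ in this sum add up to $(3/16\pi+o(1))T^2$ as $T\to\infty$. So a typical eigenspace has the covariance of $\fcal$ at a typical point of any given geodesic, with an error $O(q^{-1/2})$ that does not deteriorate at high energy.

\subsection{Statement of results for geodesics}

\begin{maintheo}\label{GEO}
Let $f\in C_c(S)$ and $\epsilon>0$. There is $q_0$ such that the following holds for every $q\ge q_0$ and every geodesic $\gamma$ of $M_q$. Almost every eigenbasis has a subsequence of lower density at least $1-\epsilon$ along which
\begin{align*}
\Big|\frac1{\lambda_j}\sum_{t+i\tau\in S:\ \phi_j^{\C}(\gamma(t+i\tau))=0}f(t+i\tau)-\frac1\pi\int_\R f\,dt\Big|&\le\epsilon,\\
\Big|\frac1{\lambda_j}\sum_{t\in\R:\ \phi_j(\gamma(t))=0}f(t)-\frac1{\pi\sqrt2}\int_\R f\,dt\Big|&\le\epsilon .
\end{align*}
\end{maintheo}

Thus the answer to Zelditch's question on these surfaces is $1/\sqrt2$, up to the stated error. The geodesic need not be periodic or asymmetric.

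\subsection{Statement of results for nodal sets and nodal domains}

\begin{maintheo}\label{NOD}
Let $\epsilon>0$. There is $q_0$ such that, for every $q\ge q_0$, almost every eigenbasis of $M_q$ has a subsequence $\scal$ of lower density at least $1-\epsilon$ with the following properties.
\begin{enumerate}
\item[(a)] For every $f\in C(M_q)$,
$$\limsup_{j\in\scal}\Big|\frac1{\lambda_j}\int_{\ncal_{\phi_j}}f\,d\hcal^1-\frac1{2\sqrt2}\int_{M_q}f\,dV\Big|\le\epsilon\,V_q\,\|f\|_\infty .$$
\item[(b)] For every $j\in\scal$,
$$\Big|\frac{N(\phi_j)}{V_q\lambda_j^2}-c_{NS}\Big|\le\epsilon .$$
\end{enumerate}
\end{maintheo}

By (a), every weak limit along $\scal$ of the normalized nodal measures is within $O(\epsilon)$ of normalized area in total variation. Since $j\sim V_q\lambda_j^2/4\pi$, part (b) with $\epsilon<c_{NS}$ gives $N(\phi_j)\gg j$ along $\scal$, which matches Courant's upper bound in order of magnitude.

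Asymptotics as in (b) were proved by Nazarov--Sodin for random spherical harmonics \cite{NS1}, and by Bourgain for certain toral eigenfunctions \cite{Bou}. In both cases the flow is integrable and the multiplicities are unbounded. In negative curvature, the lower bounds of \cite{GRS,JZ,JJ,Ju,Z2,Ze} count domains which meet the axis of a reflection. They are logarithmic in general \cite{Z2}, and reach $\lambda^{1/6-\epsilon}$ in compact parts of the modular surface \cite{Ze}. We know of no earlier example of a closed negatively curved surface with $\limsup N(\phi_j)/j>0$.

\subsection{Statement of results for the modular surface}
The same estimates give a result in which there is no cover and no random choice.

\begin{maintheo}\label{MOD}
Let $J=\{iy:y_0\le y\le y_1\}$ with $1<y_0<y_1$. Among the even Hecke--Maass cusp forms $\phi_j$ for $SL_2(\Z)$, those with fewer than $\delta\lambda_j$ sign changes on $J$ have upper density $O_J(\delta^{1/2})$.
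\end{maintheo}

The order $\lambda_j$ is the one predicted in \cite{GRS}. The earlier unconditional bounds are $\lambda_j^{1/8-\epsilon}$ for almost all forms \cite{Ju} and $\lambda_j^{1/6-\epsilon}$ for all forms \cite{Ze}. We use an inequality from \cite{Ze} for Theorem \ref{MOD} only.

\subsection{Discussion of the proofs}
High multiplicity makes a random element of $E$ nearly Gaussian, but it says nothing about the covariance. The function $\Pi_E(z,z)$ could be concentrated on a set whose area tends to zero with the wavelength, and quantum ergodicity would not detect this. The main work is therefore Proposition \ref{LWL}.

We realize $\Pi_E(z,z')$ as a Fourier coefficient of one spectral component of a theta function $\theta(z,z';w)$. Although $V_q$ is of order $q^3$, this theta function is automorphic in $w$ for a group of index $O(q^2)$. That accounts for the factor $q^{-1/2}$. In the real domain, the component of frequency $r$ is damped by $e^{-\pi r/2}$. We remove the damping by continuing $w$ into the Grauert tube, to within about $1/T$ of its boundary. The $L^2$ norm there is controlled by the number of orthogonal pairs of lattice vectors in a thin slab. After averaging along a geodesic, we can count these pairs with no logarithmic loss. This is essential, since any unbounded loss in $T$ would overwhelm the gain $q^{-1/2}$ on a fixed surface.

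Several ideas come from elsewhere. Norms of theta kernels were applied to fourth moments by Khayutin--Steiner \cite{KS} and Khayutin--Nelson--Steiner \cite{KNS}. From \cite{KNS} we take the subtraction of two kernels and the reduction to pairs of equal determinant. The eigenvalue aspect of the fourth moment is studied in \cite{St,AH}. Splitting a quaternionic theta function into its scalar and trace zero parts is a device of Nelson \cite{Ne}. Continuation to the edge of the tube is the method of Bernstein--Reznikov \cite{BR}. Local limits are used as in \cite{Bou,ABL,In}. The subharmonic compactness argument in \S\ref{GEOPF} adapts that of \cite{Z}, and \S\ref{NODPF} uses arguments of \cite{DF,NS2}.

\subsection{Remaining problems}
We do not prove \eqref{PRED} with zero error on any one surface, nor for every eigenbasis, and we do not compute $q_0$. The method is arithmetic and does not apply to general surfaces with ergodic flow.

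\section{Grauert tubes of hyperbolic surfaces}\label{TUBE}

The maximal Grauert tube of $\HH$ is $\HH_\C=\{(w_1,\bar w_2):w_1,w_2\in\HH\}$, and its real points are those with $w_1=w_2$. We write $w=u+iv$ and $v_k=\Im w_k$. The complexified geodesics are
$$\gamma_g(s)=\big(g(ie^s),\,g(-ie^s)\big),\qquad s\in S .$$
For fixed $\tau$, the points $\gamma_g(i\tau)$ fill out the hypersurface
\begin{equation}\label{LEVEL}
\cosh\frac{d(w_1,w_2)}2=\frac{|w_1-\bar w_2|}{2\sqrt{v_1v_2}}=\frac1{\cos\tau}.
\end{equation}
The function $\Phi_r(2s)$ is holomorphic and even on $S$. For $0<\tau<\pi/2$, Mehler's formula reads
\begin{equation}\label{MEHLER}
\Phi_r(2i\tau)=\frac{\sqrt2}\pi\int_0^{2\tau}\frac{\cosh ry}{\sqrt{\cos y-\cos2\tau}}\,dy .
\end{equation}

Let $\Gamma'\subset G$ be a lattice with a unitary character $\chi$. If $F$ is a function on $\HH_\C$ which transforms by $\chi$, put
$$F_s(g)=F(\gamma_g(s)),\qquad \|F\|_\tau=\|F_{i\tau}\|_{L^2(\Gamma'\backslash G)}.$$
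Haar measure is normalized so that $\|F\|_0$ is the norm in $L^2(\Gamma'\backslash\HH)$. The next Lemma is a form of Gutzmer's formula (compare \cite{BR,Fa}).

\begin{lem}\label{GUTZ}
Let $F$ be holomorphic on $\HH_\C$, transform by $\chi$, and be bounded on each set $\{d(w_1,w_2)\le R\}$. Let $\{f_k\}$ be orthonormal eigenfunctions in $L^2(\Gamma'\backslash\HH,\chi)$ with spectral parameters $r_k\ge0$. Then
\begin{equation}\label{GUTZ1}
\sum_k|\langle F,f_k\rangle|^2\,\Phi_{r_k}(2i\tau)\le\|F\|_\tau^2,
\end{equation}
with equality if $F|_\HH$ is a multiple of one $f_k$. If $\cos\tau=1/T$ and $T\ge2$, then
\begin{equation}\label{GUTZ2}
\sum_{r_k\le T}e^{\pi r_k}|\langle F,f_k\rangle|^2\ll\|F\|^2_\tau
\end{equation}
with an absolute constant.
\end{lem}

\begin{proof}
Let $\hcal_k\subset L^2(\Gamma'\backslash G,\chi)$ be the closed span of the right translates $R(h)f_k$, and let $p_k$ be the projection onto it. For every right $SO(2)$-invariant $\psi$, the mean value property gives
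$$\langle R(h)f_k,\psi\rangle=\Phi_{r_k}(d(i,hi))\,\langle f_k,\psi\rangle .$$
Hence the $\hcal_k$ are mutually orthogonal, and $p_kF_0=\langle F,f_k\rangle f_k$.

By the boundedness assumption, $s\mapsto F_s$ is a holomorphic map from $S$ to $L^2$. For real $s$ we have $F_s=R(a_s)F_0$, so
$$\langle p_kF_s,p_kF_{-\bar s}\rangle=|\langle F,f_k\rangle|^2\,\Phi_{r_k}(2s).$$
Both sides are holomorphic in $s$. Setting $s=i\tau$ and summing over $k$ gives \eqref{GUTZ1}. If $F_0\in\hcal_k$, then $F_s\in\hcal_k$ for all $s$, and equality holds.

For \eqref{GUTZ2}, take $\tau>0$ and put $\eta=\pi-2\tau\le\pi/T$. For $\pi-2\eta\le y\le\pi-\eta$ and $r\le T$, we have $\cos y-\cos2\tau\le2\eta^2$ and $\cosh ry\gg e^{\pi r}$. So \eqref{MEHLER} gives $\Phi_r(2i\tau)\gg e^{\pi r}$.
\end{proof}

\begin{cor}\label{GROWTH}
An eigenfunction $\phi$ of $M_q$ with $\lambda\ge1$ extends holomorphically to $\HH_\C$. For $\eta>0$, $|\tau|+2\eta\le\pi/2$ and every geodesic $\gamma$,
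$$|\phi^\C(\gamma(t+i\tau))|\ll_\eta e^{(|\tau|+\eta)\lambda}\|\phi\|_{L^2(M_q)} .$$
\end{cor}

\begin{proof}
By Helgason's theorem \cite{He}, $\phi$ is obtained by pairing a power of the Poisson kernel with a boundary functional. The Poisson kernel extends to $\HH_\C$ without zeros or poles, which gives the extension. By \eqref{MEHLER} and the equality case of \eqref{GUTZ1}, $\|\phi^\C\|_{\tau'}\ll_\eta e^{|\tau'|\lambda}\|\phi\|$ for $|\tau'|\le\pi/2-\eta$. Integrate the square over $|\tau'|\le|\tau|+\eta$, and apply the sub-mean value inequality on a small ball in $\HH_\C$. The multiplicity with which this ball maps to $\Gamma(q)\backslash\HH_\C$ is bounded in terms of $\Gamma(1)$.
\end{proof}

\section{Lattice points along a geodesic}\label{COUNT}

In this section and the next we also allow $\ocal=M_2(\Z)$, and any $q\ge1$. We use the coordinates
$$X=\begin{pmatrix}x_0+x_2&x_3+x_1\\x_3-x_1&x_0-x_2\end{pmatrix},\qquad P(X)=x_0^2+x_1^2,\qquad Q(X)=x_2^2+x_3^2 .$$
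Then $P-Q=\det X$, and $2(P+Q)$ is the squared Hilbert--Schmidt norm.

Fix a lattice $\Lambda$ in the trace zero part of $B$. On it we have the rational bilinear form $\langle\xi,\xi'\rangle=x_1x_1'-x_2x_2'-x_3x_3'$, which is invariant under conjugation, and a fixed Euclidean norm $|\xi|$. Let $g$ lie in a fixed compact set $\Omega\subset G$, on which the constants may depend, and let $0\le t\le1$. From now on $x_1,x_2,x_3$ denote the coordinates of $(ga_t)^{-1}\xi\,ga_t$, and $\bb=(x_2,x_3)$. Thus $|\xi|\asymp|x_1|+|\bb|$. Define
\begin{gather*}
\Sigma=\{\xi:|x_1|\le\delta,\ |\bb|\le H\},\\
\pcal_t(\delta,H)=\#\{(\xi,\xi')\in(\Lambda\cap\Sigma)^2:\langle\xi,\xi'\rangle=0\}.
\end{gather*}

\begin{lem}\label{PAIRS}
There is an absolute constant $C$ such that, for $\delta>0$ and $H\ge1$,
$$\int_0^1\pcal_t(\delta,H)\,dt\ll(1+\delta)^C\big(\delta^{2/5}H^2+H\big).$$
\end{lem}

\begin{proof}
We write $\lesssim$ for $\ll$ up to a fixed power of $1+\delta$. Call $\xi\ne0$ \emph{flat} if $|x_1|\le|\bb|/2$, and \emph{transversal} if it is flat and $|x_3|\ge|\bb|/2$. For $A\gg1$ and $0<\eta\le\delta$, we claim the following bounds for vectors $\xi\in\Lambda$:
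\begin{align}
\#\{|\xi|\le A,\ |x_1|\le\delta\}&\lesssim A^2\quad\text{for every }t,\label{CA}\\
\int_0^1\#\{|\xi|\le A,\ |x_1|\le\eta,\ \xi\text{ transversal}\}\,dt&\ll\eta A^2,\label{CB}\\
\int_0^1\#\{|\xi|\le A,\ |x_1|\le\eta\}\,dt&\lesssim\eta^{1/2}A^2+A.\label{CC}
\end{align}
A box with sides $A_1,A_2,A_3$ contains $\ll\prod(1+A_k)$ lattice points, which gives \eqref{CA}. Next, $\dot x_1=-x_3$ and $\dot x_3=-x_1$. So $x_1(t)$ has at most two intervals of monotonicity, and
\begin{equation}\label{SUBLEVEL}
\operatorname{meas}\{t:|x_1|\le\eta,\ |x_3|\ge y\}\le4\eta/y .
\end{equation}
Taking $y\asymp|\xi|$ and summing over $\xi$ gives \eqref{CB}. For \eqref{CC}, put $y=\eta^{1/2}A$. The vectors with $|x_3|\le y$ number $\lesssim A(1+y)$, and by \eqref{SUBLEVEL} the others contribute $\ll A^3\eta/y$.

By \eqref{CC}, pairs containing the zero vector contribute $\lesssim\delta^{1/2}H^2+H$. A nonzero vector in $\Lambda\cap\Sigma$ which is not flat has $|\xi|\ll\delta$, so there are $\ll\delta^3$ such vectors. By \eqref{CA}, pairs containing one of them contribute $\lesssim\delta^3H^2$.

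It remains to count pairs of flat vectors. Put $\|\xi\|=\max(|x_1|/\delta,|\bb|/H)$. A flat primitive vector $\xi\in\Sigma$ satisfies $1\ll|\xi|\ll H\|\xi\|$ and has at most $2/\|\xi\|$ nonzero integer multiples in $\Sigma$. Call its line \emph{rich} if $\Lambda\cap\Sigma\cap\xi^\perp$ spans the plane $\xi^\perp$.

\smallskip
\emph{Pairs with a rich line.} A vector $\xi'\in\Sigma\cap\xi^\perp$ satisfies $\bb'\cdot\bb=x_1x_1'$. Parametrizing this plane by $x_1'$ and the component of $\bb'$ normal to $\bb$, we see that $\Sigma\cap\xi^\perp$ has area $\ll\delta H$. The lattice $\Lambda\cap\xi^\perp$ has covolume $\gg|\xi|$, because $\xi$ is primitive and the form is rational and nondegenerate. A symmetric convex plane set containing two independent lattice points contains $\ll\text{area}/\text{covolume}$ lattice points. Hence these pairs number
$$\ll\delta H\sum_\xi\frac1{|\xi|\,\|\xi\|},$$
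where the sum is over flat primitive $\xi\in\Sigma$. Decompose dyadically, with $\|\xi\|\asymp\eta$ and $|\xi|\asymp A$, where $H^{-1}\ll\eta\le1$ and $1\ll A\ll\eta H$. By \eqref{CC}, the integral over $t$ is
$$\lesssim\delta H\sum_{\eta,A}\frac{(\eta\delta)^{1/2}A^2+A}{\eta A}
\lesssim\delta H\sum_\eta\Big(\eta^{1/2}H+\frac{\log(2+\eta H)}\eta\Big)\ll\delta H^2 .$$

\emph{Pairs with no rich line.} Now each of the two lines determines the other. Moreover $|\bb\cdot\bb'|=|x_1x_1'|\le|\bb||\bb'|/4$. If neither vector were transversal, we would have $|\bb\cdot\bb'|\ge|\bb||\bb'|/2$. So one of them is transversal. By H\"older's inequality, these pairs contribute
$$\ll\Big(\int_0^1\sum_{\xi\text{ transversal}}\|\xi\|^{-5/2}dt\Big)^{2/5}\Big(\int_0^1\sum_{\xi'\text{ flat}}\|\xi'\|^{-5/3}dt\Big)^{3/5},$$
with both sums over $\Lambda\cap\Sigma$. By \eqref{CB}, the mean number of transversal vectors with $\|\xi\|\le\eta$ is $\ll\eta^3\delta H^2$. By \eqref{CA}, the number of flat vectors with $\|\xi'\|\le\eta$ is $\lesssim\eta^2H^2$. Both dyadic sums over $\eta\le1$ converge, and the product is $\lesssim\delta^{2/5}H^2$.
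\end{proof}

Fix $c>0$, put $\gcal(\xi)=\exp\big(-c(v_1x_1^2+v_2|\bb|^2)\big)$, and define
$$\ecal_{ga_t}(v_1,v_2)=\sum_{\substack{\xi,\xi'\in\Lambda\setminus0\\ \det\xi=\det\xi'}}\gcal(\xi)\gcal(\xi').$$

\begin{cor}\label{ENERGY}
There is $c'>0$ such that, for $v_1\ge1/2$,
$$\int_0^1\ecal_{ga_t}(v_1,v_2)\,dt\ll
\begin{cases}v_1^{-1/5}v_2^{-1}+v_2^{-1/2},&0<v_2\le1,\\ e^{-c'v_1}+e^{-c'v_2},&v_2\ge1.\end{cases}$$
\end{cor}

\begin{proof}
If $\det\xi=\det\xi'$, then $\xi+\xi'$ and $\xi-\xi'$ are orthogonal. So at most $\pcal_t(2kv_1^{-1/2},2kv_2^{-1/2})$ terms are $\ge e^{-ck^2}$. Summing over $k\ge1$ and applying Lemma \ref{PAIRS} gives the first case. In the second case $\min(v_1,v_2)\ge1/2$, and we simply drop the condition on the determinants.
\end{proof}

\section{The theta kernel in the complex domain}\label{THETA}

For $z=h\cdot i$ and $z'=h'\cdot i$, put $P_\beta=P(h^{-1}\beta h')$ and $Q_\beta=Q(h^{-1}\beta h')$. With $e(x)=e^{2\pi ix}$, define
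$$\theta(z,z';w_1,\bar w_2)=\frac{w_1-\bar w_2}{2i}\sum_{\beta\in q^{-1}+\ocal}e(w_1P_\beta-\bar w_2Q_\beta).$$
This function is holomorphic on $\HH_\C$ and is $\Gamma(q)$-invariant in each of $z$ and $z'$. We write $\theta(z,z';w)$ for its restriction to $w_1=w_2=w$.

\subsection{Automorphy}
With the form $(\alpha,\beta)=\operatorname{tr}(\alpha\bar\beta)$, the order $\ocal$ is an even lattice of signature $(2,2)$. Let $\ocal'$ be the dual lattice. For $\mu\in\ocal'/\ocal$ and real scalars $x,y$, put
$$\vartheta_\mu(w;x,y)=v\sum_{\alpha\in\mu+\ocal}e\big(wP_{\alpha+y}-\bar wQ_{\alpha+y}-(\alpha+\tfrac y2,x)\big).$$
The transformation law of Siegel theta functions \cite[Theorem 4.1]{Bo} states that the vector $\vartheta=(\vartheta_\mu)$ satisfies
$$\vartheta(\sigma w;ax+by,cx+dy)=\omega(\sigma)\,\vartheta(w;x,y),\qquad\sigma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2(\Z).$$
Here $\omega$ is the Weil representation. It is unitary and independent of $z,z',x,y$. Since the rank is even, it is trivial on a principal congruence subgroup of some level $N_0\ge3$ depending only on $\ocal$.

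Now $\theta(z,z';w)=\vartheta_0(w;0,1/q)$. Taking $(x,y)=(-b/q,a/q)$ and continuing analytically, we obtain
\begin{equation}\label{CUSPS}
\theta(z,z';\sigma w_1,\sigma\bar w_2)=\frac{w_1-\bar w_2}{2i}\sum_{\beta\in a/q+\ocal'}c_\sigma(\beta)\,e(w_1P_\beta-\bar w_2Q_\beta),
\end{equation}
where $|c_\sigma(\beta)|\le1$ and $c_\sigma$ does not depend on $z,z'$. If $\sigma$ belongs to
$$\Gamma'_q=\{\sigma\in SL_2(\Z):\ \sigma\equiv I\ (N_0),\ \ a\equiv1\ (q),\ \ b\equiv0\ (q)\},$$
then $x$ and $y-1/q$ are integers, and the law becomes $\theta\circ\sigma=e(ab/q^2)\,\theta$. So $\theta$ transforms by a unitary character of $\Gamma'_q$. No condition modulo $q$ is placed on $c$. Thus the index of $\Gamma'_q$ and the width $W$ of its cusp at $\infty$ satisfy
\begin{equation}\label{INDEX}
[SL_2(\Z):\Gamma'_q]\le N_0^3q^2,\qquad W=\operatorname{lcm}(N_0,q)\ge q .
\end{equation}

\subsection{The norm near the boundary of the tube}
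Let $T\ge2$ and $\cos\tau=1/T$, and let $z_1,z_2$ lie within distance $A/T$ of $i$. Given a probability measure $dg'$ on $\Omega$, put
\begin{equation}\label{FG}
\theta_g=\theta(gz_1,gz_2;\cdot),\qquad F^g=\theta_g-\int_\Omega\int_0^1\theta_{g'a_t}\,dt\,dg' .
\end{equation}

\begin{prop}\label{NORM}
Each $F^g$ satisfies the hypotheses of Lemma \ref{GUTZ} for $\Gamma'_q$. Uniformly for $g\in\Omega$,
$$\int_0^1\|F^{ga_t}\|_\tau^2\,dt\ll_{A,\Omega}q^2T^2 .$$
\end{prop}

\begin{proof}
By convexity, it suffices to estimate $F=\theta_g-\theta_{g'}$ and then to average $g$ and $g'$ over unit geodesic segments starting in $\Omega$. Choose $\Lambda$ and an integer $m\ge1$ such that $\ocal'\subset m^{-1}\Z+\Lambda$ and $\det\Lambda\subset m^{-1}\Z$. In \eqref{CUSPS} write
$$\beta=x_0+\xi,\qquad x_0\in a/q+m^{-1}\Z,\quad\xi\in\Lambda .$$
The lattice $\Lambda$ does not depend on $q$.

The terms with $\xi=0$ are the same in $\theta_g$ and $\theta_{g'}$, so they cancel. If $v_1\ge1/2$ and $d(w_1,w_2)\le R$, the sum of the remaining terms decays exponentially in $v_1$. Since $SL_2(\Z)$ moves any $w_1$ into the region $v_1\ge1/2$, the function $F$ is bounded on $\{d(w_1,w_2)\le R\}$.

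Write $z_k=h_k\cdot i$ with $h_k=I+O_A(1/T)$. The matrices $X=h_1^{-1}g^{-1}\beta gh_2$ and $Y=g^{-1}\beta g$ differ by a linear map $I+O_A(1/T)$. Hence
$$P(Y)\ll P(X)+T^{-2}Q(X),\qquad Q(Y)\ll Q(X)+T^{-2}P(X).$$
On the hypersurface \eqref{LEVEL}, both $v_1/v_2$ and $v_2/v_1$ are at most $4T^2$. Therefore, with $c=c(A)>0$,
\begin{equation}\label{MAJ}
|e(w_1P_\beta-\bar w_2Q_\beta)|=e^{-2\pi(v_1P(X)+v_2Q(X))}\le e^{-cv_1x_0^2}\,\gcal(\xi).
\end{equation}

Parametrize the hypersurface by $w_1=u+iv$ and $w_2=u+v\zeta$, where $\zeta$ runs over a hyperbolic circle centered at $i$. Let $\E_\zeta$ be the rotation invariant average over this circle, and put $\kappa=\Im\zeta$. Then $\E_\zeta\kappa=1$, because $\Im\zeta$ is harmonic. Covering a fundamental domain by Siegel sets gives
$$\|F\|_\tau^2\le\sum_{\sigma\in\Gamma'_q\backslash SL_2(\Z)}\E_\zeta\int_{1/2}^\infty\int_0^m|F(\sigma w_1,\sigma\bar w_2)|^2\,du\,\frac{dv}{v^2}.$$

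By \eqref{LEVEL}, the prefactor in \eqref{CUSPS} has squared modulus $T^2v^2\kappa$. The term indexed by $\beta$ depends on $u$ only through the factor $e(ux_0^2)\,e(u\det\xi)$. Fix $x_0$. By Parseval's identity and \eqref{MAJ}, the sum over $\xi\ne0$ belonging to $\theta_g$ has norm $\ll e^{-cx_0^2/2}\,\ecal_g(v,\kappa v)^{1/2}$ in $L^2([0,m],du)$. We sum over $x_0$ by the triangle inequality and use \eqref{INDEX}:
$$\|F\|_\tau^2\ll q^2T^2\,\E_\zeta\int_{1/2}^\infty\kappa\,\big(\ecal_g+\ecal_{g'}\big)(v,\kappa v)\,dv .$$
After averaging along the two geodesic segments, Corollary \ref{ENERGY} bounds the integral by a constant times
$$\int_{1/2}^\infty v^{-6/5}dv+\int_0^1y^{-1/2}dy+\kappa\int_0^\infty\big(e^{-c'v}+e^{-c'\kappa v}\big)dv\ll1+\kappa .$$
Applying $\E_\zeta$ completes the proof.
\end{proof}

\section{The local Weyl law: Proof of Proposition \ref{LWL}}

We need the upper bound in Kuznetsov's sum formula, with its dependence on the width of the cusp.

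\begin{lem}\label{KUZ}
Let $\Gamma'\subset SL_2(\Z)$ have finite index and cusp width $W$ at $\infty$, and let $0<\nu\le1$. Let $\{f_k\}$ be orthonormal Maass cusp forms for $\Gamma'$ with a common unitary character, such that $f_k(w+W)=e(\nu W)f_k(w)$. Write the coefficient of $e(\nu u)$ in $f_k$ as $\rho_k\sqrt v\,K_{ir_k}(2\pi\nu v)$. Then
$$\sum_{r_0\le r_k\le T}e^{-\pi r_k}|\rho_k|^2\ll T^2/W,$$
where $r_0$ and the implied constant are absolute.
\end{lem}

\begin{proof}
The rectangle $0<u<W$, $1<v<2$ embeds in $\Gamma'\backslash\HH$. Let $\psi_n$ equal $e(\nu u)v^{1/2-in}$ on it and vanish elsewhere. Then $\|\psi_n\|^2=W\log2$, and
$$\langle f_k,\psi_n\rangle=W\rho_k\int_1^2K_{ir_k}(2\pi\nu v)\,v^{in}\,\frac{dv}v .$$
Uniformly for $0<x\le4\pi$, the power series of the Bessel function gives
$$K_{ir}(x)=\frac12\sum_\pm\Gamma(\pm ir)\,(x/2)^{\mp ir}\big(1+O(1/r)\big),$$
and $|\Gamma(ir)|\asymp r^{-1/2}e^{-\pi r/2}$. If $n$ is large and $|r_k-n|\le1$, the term with the upper sign dominates the integral. Thus $|\langle f_k,\psi_n\rangle|\gg W|\rho_k|\,n^{-1/2}e^{-\pi r_k/2}$. Bessel's inequality gives $\sum_{|r_k-n|\le1}e^{-\pi r_k}|\rho_k|^2\ll n/W$, and we sum over $n$.
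\end{proof}

\begin{proof}[Proof of Proposition \ref{LWL}]
We return to a division algebra and $q\ge3$. For an eigenspace $E$ put
$$\theta^E(z,z';w)=\int_{M_q}\theta(z,y;w)\,\Pi_E(y,z')\,dV(y).$$
Every $\beta\in q^{-1}+\ocal$ has $\nu=\det\beta\ne0$. It acts on $\HH$ as an isometry, anticonformally if $\nu<0$, and $P_\beta+Q_\beta=|\nu|\cosh d(z,\beta z')$. So the coefficient of $e(\nu u)$ in $\theta$ is
$$v\sum_{\det\beta=\nu}e^{-2\pi|\nu|v\cosh d(z,\beta z')}.$$
For $\phi\in E$ we have the classical Selberg transform
$$\int_\HH e^{-a\cosh d(z,y)}\phi(y)\,dV(y)=\sqrt{8\pi/a}\;K_{ir_E}(a)\,\phi(z).$$
Unfolding therefore gives
\begin{equation}\label{UNFOLD}
\theta^E(z,z';w)=\sum_{\nu\ne0}\frac2{\sqrt{|\nu|}}\Big(\sum_{\substack{\beta\in(q^{-1}+\ocal)/\Gamma(q)\\\det\beta=\nu}}\Pi_E(\beta^{-1}z,z')\Big)\sqrt v\,K_{ir_E}(2\pi|\nu|v)\,e(\nu u).
\end{equation}
In particular, $\theta^E$ is an eigenfunction in $w$ with eigenvalue $\lambda_E^2$. The elements with $\nu=q^{-2}$ form the single coset $q^{-1}\Gamma(q)$, so the corresponding coefficient is $2q\,\Pi_E(z,z')$.

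If $E$ consists of the constants, \eqref{UNFOLD} does not depend on $z,z'$, and it cancels in \eqref{FG}. In \eqref{CUSPS}, the term $\beta=0$, if present, is independent of $z'$ and contributes to no other $\theta^E$. The rest of \eqref{CUSPS} decays exponentially as $v\to\infty$, together with all its derivatives in $z'$. Hence the remaining $\theta^E$ are cusp forms, and their sum converges uniformly in $w$. We obtain a decomposition
$$F^g|_\HH=\sum_{\lambda_E>0}F^g_E$$
into Maass cusp forms for $\Gamma'_q$. They are orthogonal because their eigenvalues are distinct.

The function $g\mapsto\Pi_E(gz_1,gz_2)$ is left $\Gamma(1)$-invariant, since $\Gamma(1)$ acts on $M_q$ by isometries. So we may assume that $g$ lies in a compact fundamental domain $\Omega$ for $\Gamma(1)$. Let $dg'$ in \eqref{FG} be normalized Haar measure on $\Omega$. By the mean value property, the average of $\Pi_E(g'z_1,g'z_2)$ is $V_q^{-1}\dim E\cdot\Phi_{r_E}(d(z_1,z_2))$. Hence the Fourier coefficient of $F^g_E$ at $\nu=q^{-2}$ is $2qR_E(g)$, where
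$$R_E(g)=\Pi_E(gz_1,gz_2)-\frac{\dim E}{V_q}\Phi_{r_E}(d(z_1,z_2)).$$

When $F^g_E\ne0$, put $f_E=F^g_E/\|F^g_E\|$ and let $\rho_E$ be its coefficient at $\nu=q^{-2}$. Then $2q|R_E(g)|=|\rho_E|\,|\langle F^g,f_E\rangle|$. By Cauchy--Schwarz, Lemma \ref{KUZ}, \eqref{GUTZ2} and \eqref{INDEX},
\begin{align*}
2q\sum_{T/2<\lambda_E\le T}|R_E(g)|&\le\Big(\sum e^{-\pi r_E}|\rho_E|^2\Big)^{1/2}\Big(\sum e^{\pi r_E}|\langle F^g,f_E\rangle|^2\Big)^{1/2}\\
&\ll Tq^{-1/2}\,\|F^g\|_\tau .
\end{align*}
Replace $g$ by $ga_t$ and integrate over $t$. By Proposition \ref{NORM}, the right side becomes $O_A(q^{1/2}T^2)$. Dividing by $2q$ completes the proof.
\end{proof}

\section{Gaussian limits of eigenfunctions}

We define a probability measure $\PP_{q,T}$ on eigenfunctions. First choose an eigenspace $E$ with $T/2<\lambda_E\le T$, with probability proportional to $\dim E$. Then put
$$\phi=\sqrt{V_q/\dim E}\ \sum_k c_k\phi_{E,k},\qquad\lambda=\lambda_E,$$
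where $\{\phi_{E,k}\}$ is an orthonormal basis of $E$ and the $c_k$ are independent standard Gaussians. Given $E$, the line $\R\phi$ is uniformly distributed in $E$.

\begin{lem}\label{LLN}
Fix $q$. Suppose that a property of the line $\R\phi$ fails with $\PP_{q,T}$-probability at most $\epsilon/8$ for all large $T$. Then, in almost every eigenbasis, it holds on a set of lower density at least $1-\epsilon$.
\end{lem}

\begin{proof}
The proportion of basis vectors with $T/2<\lambda_j\le T$ for which the property fails has mean at most $\epsilon/8$. By independence of the eigenspaces, its variance is at most $\max\dim E/\sum\dim E$. This is $O_q(1/T)$ by the remainder estimate in Weyl's law. By Chebyshev and Borel--Cantelli, almost surely the proportion is at most $\epsilon/5$ for all large $T=2^n$. The eigenvalue counting function grows by a factor $4+o(1)$ from $2^{n-1}$ to $2^n$, so the failures have upper density at most $4\epsilon/5$.
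\end{proof}

By Weyl's law there is $T(q)\ge\max(V_q,T_0)$ such that $\sum_{T/2<\lambda_E\le T}\dim E\ge V_qT^2/20$ for all $T\ge T(q)$. Call a sequence of pairs $(q,T)$ \emph{admissible} if $q\to\infty$ and $T\ge T(q)$. There is no upper bound on $T$. Consequently, if a probability tends to zero along every admissible sequence, then for each sufficiently large fixed $q$ it is at most $\epsilon/8$ for all $T\ge T(q)$, and Lemma \ref{LLN} applies. Since $\E\|\phi\|^2=V_q\le T$, along admissible sequences we have
\begin{equation}\label{LOGNORM}
\E\big(\lambda^{-1}\log_+\|\phi\|\big)^2\to0 .
\end{equation}

Identify $T_i\HH$ with $\R^2$, with the first axis tangent to $t\mapsto a_ti$, and put
$$\phi_g(x)=\phi\big(g\exp_i(x/\lambda)\big),\qquad X_g(s)=\phi^\C\big(\gamma_g(s/\lambda)\big).$$
Let $X$ be the entire extension of $s\mapsto\fcal(s,0)$.

\begin{prop}\label{GAUSS}
Take an admissible sequence and any sequence of elements $g\in G$. Let $t$ be uniform in a fixed bounded interval and independent of $\phi$. Then $\phi_{ga_t}\to\fcal$ in law in $C^1_{loc}(\R^2)$, and $X_{ga_t}\to X$ in law for locally uniform convergence on $\C$. The same holds if $ga_t$ is replaced by a uniformly distributed point of $\Gamma(q)\backslash G$.
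\end{prop}

\begin{proof}
First use the scale $T$, and put $\psi(x)=\phi(ga_t\exp_i(x/T))$. Given $(E,t)$, this is a centered Gaussian field. Its covariance $C(x,y)$ is $V_q/\dim E$ times the value of $\Pi_E$ at the corresponding points. Recall that $\Phi_r(d/r)\to J_0(d)$ locally uniformly as $r\to\infty$. So Proposition \ref{LWL} gives
\begin{equation}\label{COV}
\E\,\big|C(x,y)-J_0\big(\tfrac\lambda T|x-y|\big)\big|\to0,
\end{equation}
uniformly for bounded $x,y$.

In particular, $\E\|\psi\|^2_{L^2(B_R)}$ is bounded for every $R$. By interior elliptic estimates, the laws of $\psi$ are tight in $C^1_{loc}$. Pass to a subsequence on which $\lambda/T$ converges in law to some $\kappa\in[\frac12,1]$. Taking characteristic functions and using \eqref{COV}, we see that $(\lambda/T,\psi)$ converges in law to $(\kappa,\fcal(\kappa\,\cdot))$, with $\fcal$ independent of $\kappa$. Undoing the dilation proves the first claim.

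For the second claim it remains to prove tightness. The function $\phi(z)e^{\lambda y}$ is harmonic on $\HH\times\R$. The interior analyticity estimate on a ball of radius $CR/\lambda$, with $C$ absolute, gives
$$\sup_{|s|\le R}|X_g(s)|\ll_R\|\phi_g\|_{L^2(B_{CR})}$$
for large $\lambda$, and tightness follows. The last claim is proved in the same way, after averaging Proposition \ref{LWL} over $g$.
\end{proof}

\section{Real and complex intersections: Proof of Theorem \ref{GEO}}\label{GEOPF}

Let $Z$ be $\lambda^{-1}$ times the counting measure of the zeros of $\phi^\C\circ\gamma$ in $S$. Write $Z=Z^\R+Z'$, where $Z^\R$ counts the real zeros. Put
$$d_\R=\frac1{\pi\sqrt2},\qquad d'=\frac1\pi-d_\R .$$
By Lemma \ref{LLN}, Theorem \ref{GEO} follows from the next statement.

\begin{prop}\label{ZEROS}
Along any admissible sequence, and for any sequence of geodesics $\gamma$, we have $Z\to\frac1\pi dt$ and $Z^\R\to d_\R\,dt$ vaguely on $S$, in probability. Here $dt$ is Lebesgue measure on the real axis.
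\end{prop}

\begin{proof}
The local limit gives lower bounds for both kinds of zeros. The growth estimate then shows that there is no room for any others.

\smallskip
\emph{Lower bounds.} Let $\delta>0$. By \S\ref{APP}(i), there are $R$ and $Y$ such that the following event has probability greater than $1-\delta^2$: the function $X$ has at least $(d_\R-\delta)R$ sign changes in $(0,R)$, and at least $(d'-\delta)R$ zeros with $0<\Re s<R$ and $0<|\Im s|<Y$. By Hurwitz's theorem, this is an open condition on holomorphic functions which are real on the real axis.

Let $I$ be a compact interval and write $\gamma=\gamma_g$. By Proposition \ref{GAUSS} and Markov's inequality, far enough along the sequence the following holds with probability at least $1-\delta$: the function $X_{ga_t}$ satisfies the condition for a proportion at least $1-\delta$ of the $t\in I$. Each zero of $\phi^\C\circ\gamma$ is counted for a set of $t$ of measure at most $R/\lambda$. Integrate over $t$ and then let $\delta\to0$. For every neighborhood $U\subset S$ of $I$, we obtain
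\begin{equation}\label{LOWER}
\big(d_\R|I|-Z^\R(U)\big)_+\to0,\qquad\big(d'|I|-Z'(U)\big)_+\to0
\end{equation}
in probability. Since $\fcal(0)\ne0$ almost surely, Proposition \ref{GAUSS} also gives
\begin{equation}\label{NONZERO}
\PP_{q,T}\Big(\sup_{[0,1]}|\phi\circ\gamma|\ge1/\lambda\Big)\to1 .
\end{equation}

\emph{Upper bounds.} Realize the sequence on one probability space. Any subsequence has a further subsequence along which, almost surely, the following hold: \eqref{LOWER} for all rational intervals $I$ and rational rectangles $U$; the inequality in \eqref{NONZERO} from some point on; and $\lambda^{-1}\log_+\|\phi\|\to0$, by \eqref{LOGNORM}. It suffices to prove convergence for each such outcome.

The functions $\lambda^{-1}\log|\phi^\C\circ\gamma|$ are subharmonic on $S$. By Corollary \ref{GROWTH}, they are locally uniformly at most $|\tau|+o(1)$. Their suprema on $[0,1]$ are at least $-o(1)$. By the compactness theorem and Hartogs' lemma \cite[Theorem 4.1.9]{Ho}, they form a precompact family in $L^1_{loc}(S)$, and every limit $p$ is subharmonic with $p\le|\tau|$ and $\max_{[0,1]}p=0$.

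Along a convergent subsequence, $Z\to\frac1{2\pi}\nabla^2p$. Adding the two bounds in \eqref{LOWER} gives
$$\frac1{2\pi}\nabla^2p\ge\frac1\pi\,dt=\frac1{2\pi}\nabla^2|\tau| .$$
So $p-|\tau|$ is subharmonic and nonpositive, and it vanishes at an interior point. By the maximum principle, $p=|\tau|$. Thus $Z\to\frac1\pi dt$. By \eqref{LOWER}, any limits of $Z^\R$ and $Z'$ dominate $d_\R\,dt$ and $d'\,dt$ respectively. Their sum is $(d_\R+d')\,dt$, so both inequalities are equalities.
\end{proof}

\section{Nodal length and nodal domains: Proof of Theorem \ref{NOD}}\label{NODPF}

In this section $dg$ is the invariant probability measure on $\Gamma(q)\backslash G$, and $\E$ includes the average over $g$. Limits are taken along an arbitrary admissible sequence unless otherwise stated. Let $n(g,\ell)$ be the number of zeros of $\phi\circ\gamma_g$ in $[0,\ell)$. Crofton's formula \cite{Sa} states that
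\begin{equation}\label{CROFTON}
\int\sum_{0\le t<\ell:\ \phi(\gamma_g(t))=0}f(\gamma_g(t))\,dg=\frac{2\ell}{\pi V_q}\int_{\ncal_\phi}f\,d\hcal^1 .
\end{equation}

\subsection{Nodal length}
We first show that exceptional geodesics do not carry many zeros.

\begin{lem}\label{UI}
$\E\,(n(g,1)/\lambda)^2\ll1$.
\end{lem}

\begin{proof}
By Corollary \ref{GROWTH} and \S\ref{APP}(iii),
$$n(g,1)\ll\lambda+\log_+\|\phi\|+\big|\log|\phi(g\cdot i)|\big| .$$
Given $E$ and $z$, the value $\phi(z)$ is Gaussian with variance $k_E(z)=V_q\Pi_E(z,z)/\dim E$. In view of \eqref{LOGNORM}, it suffices to show that $\log^2k_E$ has mean $O(\lambda^2)$ over $M_q$.

The function $k_E$ is $\Gamma(1)$-invariant and has mean one. Choose $z_0$ with $k_E(z_0)\ge1$, and let $D$ be the diameter of $\Gamma(1)\backslash\HH$. Along each geodesic issuing from $z_0$, the function $k_E$ extends holomorphically to $|\tau|<1$. It is $O(V_qe^{3\lambda})$ there by Corollary \ref{GROWTH}. Since $V_q\le2\lambda$, \S\ref{APP}(iii) gives $\int_0^D\log^2k_E\,dt\ll\lambda^2$. Integrating in polar coordinates about $z_0$ completes the proof.
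\end{proof}

Proposition \ref{ZEROS} holds for every sequence of geodesics, hence uniformly in $g$. Thus $n(g,1)/\lambda\to d_\R$ in probability, and in mean by Lemma \ref{UI}. By \eqref{CROFTON} with $f=1$, for every fixed $R$,
\begin{equation}\label{MEAN}
\E\,\frac{n(g,R/\lambda)}R=\frac2\pi\,\E\,\frac{\hcal^1(\ncal_\phi)}{\lambda V_q}=\E\,\frac{n(g,1)}\lambda\to d_\R .
\end{equation}
Let $n_X(R)$ be the number of sign changes of $X$ in $(0,R)$. The number of sign changes is lower semicontinuous, so Proposition \ref{GAUSS} gives
$$\limsup\E\Big(d_\R-\frac{n(g,R/\lambda)}R\Big)_+\le\E\Big(d_\R-\frac{n_X(R)}R\Big)_+=:\delta_R .$$
By \S\ref{APP}(i), $\delta_R\to0$ as $R\to\infty$. Combining this with \eqref{MEAN}, we get
$$\limsup\E\,D_R(\phi)\le2\delta_R,\qquad\text{where}\quad D_R(\phi)=\int\Big|\frac{n(g,R/\lambda)}R-d_\R\Big|\,dg .$$

Fix $R$ with $\delta_R<\epsilon^2/100$. By Markov's inequality, for $q$ large and all $T\ge T(q)$, the property $D_R(\phi)\le\epsilon/2$ fails with probability at most $\epsilon/16$.

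Now fix such a $q$ and $f\in C(M_q)$, and let $\lambda\to\infty$ through eigenfunctions with this property. Apply \eqref{CROFTON} with $\ell=R/\lambda$. By uniform continuity of $f$,
$$\frac1{\lambda V_q}\int_{\ncal_\phi}f\,d\hcal^1=\frac\pi2\int f(g\cdot i)\,\frac{n(g,R/\lambda)}R\,dg+o(1).$$
Replacing $n(g,R/\lambda)/R$ by $d_\R$ changes the right side by at most $\frac\pi4\epsilon\|f\|_\infty$. Since $\frac\pi2d_\R=\frac1{2\sqrt2}$, this is the inequality in (a).

\subsection{Nodal domains}
Let $N(z,R)$ be the number of nodal domains contained in the ball $B(z,R/\lambda)$. The injectivity radii of the $M_q$ are bounded below, so this ball is embedded when $\lambda$ is large. Its area is $b\sim\pi R^2/\lambda^2$. By the Faber--Krahn inequality, $N(z,R)\ll R^2$. Proposition \ref{GAUSS}, \S\ref{APP}(ii) and bounded convergence therefore give
\begin{equation}\label{LOCALNS}
\lim_{R\to\infty}\ \limsup\ \E\Big|\frac{N(g\cdot i,R)}{\pi R^2}-c_{NS}\Big|=0 .
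\end{equation}

Mark one point in each nodal domain. Then $bN(\phi)$ is the integral over $z$ of the number of marked points in $B(z,R/\lambda)$. A domain whose marked point lies in the ball is either contained in the ball or meets its boundary. Hence
\begin{align*}
0\le bN(\phi)-\int_{M_q}N(z,R)\,dV&\le\int_{M_q}\Big(1+\#\big(\ncal_\phi\cap\partial B(z,R/\lambda)\big)\Big)dV\\
&=V_q+4\sinh(R/\lambda)\,\hcal^1(\ncal_\phi),
\end{align*}
where the last step is Poincar\'e's formula \cite{Sa}. Divide by $bV_q\lambda^2$. By \eqref{MEAN}, the right side then has expectation $O(1/R)$. Letting $R\to\infty$ and using \eqref{LOCALNS}, we obtain
$$\E\Big|\frac{N(\phi)}{V_q\lambda^2}-c_{NS}\Big|\to0 .$$
So for $q$ large and all $T\ge T(q)$, the inequality in (b) also fails with probability at most $\epsilon/16$. Applying Lemma \ref{LLN} to the two properties together proves Theorem \ref{NOD}. \qed

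\section{The modular surface: Proof of Theorem \ref{MOD}}

Take $\ocal=M_2(\Z)$, $q=1$ and $z_1=z_2=i$ in \S\ref{THETA}. The lattice $\ocal$ is unimodular, so $\theta$ is invariant under $SL_2(\Z)$. Let $\phi_j$ be the real $L^2$-normalized even Hecke--Maass cusp forms, with first Fourier coefficients $\rho_j$ as in Lemma \ref{KUZ}. The explicit form of Shimizu's lift \cite[\S1.3]{KNS} states that
$$\langle\theta(z,z;\cdot),\phi_j\rangle=c_0\,\phi_j(z)^2/\rho_j,$$
with an absolute constant $c_0\ne0$.

Let $dg'$ in \eqref{FG} be normalized Haar measure on a large ball $\Omega\subset G$. Then $\langle F^g,\phi_j\rangle=c_0(\phi_j(g\cdot i)^2-m_j)/\rho_j$. Here $m_j$ is the integral of $\phi_j^2$ against a fixed bounded density, so $m_j=O(1)$. Cover $J$ by unit segments. By \eqref{GUTZ2} and Proposition \ref{NORM},
$$\sum_{r_j\le T}\frac{e^{\pi r_j}}{|\rho_j|^2}\,\|\phi_j^2-m_j\|^2_{L^2(J)}\ll_JT^2 .$$
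By Cauchy--Schwarz, Lemma \ref{KUZ} and Weyl's law, it follows that
\begin{equation}\label{L4}
\sum_{r_j\le T}\Big(\int_J\phi_j^4\Big)^{1/2}\ll_JT^2 .
\end{equation}

Zenz \cite[Corollary 3.2]{Ze} proves that every even form with sufficiently large eigenvalue has $\gg_J\lambda_j/\int_J\phi_j^4$ sign changes on $J$. So a form with fewer than $\delta\lambda_j$ sign changes contributes $\gg_J\delta^{-1/2}$ to \eqref{L4}. There are $\asymp T^2$ even forms with $r_j\le T$, and the Theorem follows. \qed

\section{Appendix}\label{APP}

We collect the standard facts used above.

\smallskip
(i) \emph{Zeros of $X$.} On the real axis, $X$ is a stationary Gaussian process with covariance $J_0$. It is ergodic because its spectral measure has no atoms. Its real zeros are almost surely simple, and by Rice's formula their density is $\pi^{-1}\sqrt{-J_0''(0)}=d_\R$ (see \cite{CL}).

The mean counting measure of all its zeros $x+iy$ is $\frac1{2\pi}L''(y)\,dx\,dy$, where $L(y)=\E\log|X(iy)|$ is even and convex. Since $X(iy)$ is Gaussian with $\E|X(iy)|^2=I_0(2y)$, we have
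$$L(y)=\tfrac12\log I_0(2y)+O(1)=|y|+o(|y|).$$
Thus $L''$ has total mass $2$, and the density of zeros in $0<|y|<Y$ tends to $1/\pi-d_\R=d'$ as $Y\to\infty$. By the ergodic theorem, the numbers of real zeros and of such nonreal zeros with $0<x<R$, divided by $R$, converge to their densities almost surely and in mean.

\smallskip
(ii) \emph{Nodal domains of $\fcal$.} Let $N_R(\psi)$ be the number of nodal domains of $\psi$ contained in the disc $B_R$. Nazarov--Sodin \cite[Theorem 1]{NS2} prove that
$$\E\big|N_R(\fcal)/(\pi R^2)-c_{NS}\big|\to0$$
for a constant $c_{NS}>0$. For fixed $R$, Bulinskaya's lemma shows that almost surely $\fcal$ has no singular zero and its nodal set is transversal to $\partial B_R$. Hence $N_R$ is almost surely constant on a $C^1_{loc}$ neighborhood of $\fcal$.

\smallskip
(iii) \emph{A Jensen inequality.} Let $U\subset\C$ be an open rectangle and $I\subset U$ a compact real interval. Let $h$ be holomorphic on $U$ with $|h|\le1$, and let $t_0\in I$. Then both the number of zeros of $h$ in $I$ and $\|\log|h|\|_{L^2(I)}$ are $\ll_{U,I}\log(1/|h(t_0)|)$.

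Indeed, $-\log|h|$ is the sum of a nonnegative harmonic function and the Green functions of the zeros. Each zero in a fixed smaller rectangle around $I$ contributes $\gg1$ at $t_0$ and $O(1)$ in $L^2(I)$. The sum of the other terms is nonnegative and harmonic in that rectangle, so Harnack's inequality bounds it on $I$.

\end{document}
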